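\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{question}{Question}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\E}{\mathbb{E}}

\title{Measure Equivalence Rigidity of Rank One Lattices at and below $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a rank one symmetric space of noncompact type other than the hyperbolic plane, and let $Q$ be the Hausdorff dimension of its boundary. I prove that a finitely generated group which is $L^1$-measure equivalent to a lattice in $\Isom(X)$ is, modulo a finite normal subgroup, such a lattice. Bader, Furman and Sauer proved this for real hyperbolic spaces and left the complex hyperbolic case open. The proof needs less than integrability: the exponent $1$ can be lowered to $Q^{-1/2}$, and a coupling of two uniform lattices is already standard when just one of its cocycles is in $L^{1/Q}$. These improvements are new for real hyperbolic lattices too. The method also applies to Bourdon's hyperbolic buildings.
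\end{abstract}

\maketitle

\section{Introduction}

Measure equivalence is Gromov's ergodic counterpart of quasi-isometry. Two lattices in the same locally compact group are measure equivalent, and Furman \cite{Fu} showed that for a simple Lie group of higher rank there are essentially no other groups in their class. In rank one the known results need a moment condition on the equivalence (Definition~\ref{def:coupling}). The central one is the following.

\begin{thm}[Bader--Furman--Sauer \cite{BFS}]\label{thm:BFS}
Let $\G$ be a lattice in $G=\Isom(\mathbf H^n_{\mathbb R})$, $n\ge3$, and let $\Delta$ be a finitely generated group that is $L^1$-measure equivalent to $\G$. Then there is a homomorphism $\Delta\to G$ with finite kernel whose image is a lattice.
\end{thm}

For the quaternionic and Cayley hyperbolic spaces, the analogue under an $L^2$ assumption follows from the cocycle superrigidity theorems of Corlette--Zimmer \cite{CZ} and Fisher--Hitchman \cite{FH}. Neither method reaches complex hyperbolic space. Superrigidity fails there, and the proof of Theorem~\ref{thm:BFS} rests on a description of the simplices of maximal volume that is available only in the real case. Moraschini and Savini \cite{MS} proved rigidity for cocycles of complex hyperbolic lattices with maximal Cartan invariant. To my knowledge, however, the cocycle of an integrable equivalence was not known to be maximal, and the question whether Theorem~\ref{thm:BFS} holds for $\Isom(\mathbf H^n_{\mathbb C})$ has remained open.

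This paper answers that question affirmatively. It also shows that the exponent $1$, which the homological method of \cite{BFS} needs, is not the threshold for rigidity.

\subsection{Main Results}

\begin{defn}\label{def:coupling}
A \emph{coupling} of finitely generated groups $\G$ and $\La$ is a nonzero standard $\sigma$-finite measure space $(\Omega,m)$ with commuting measure preserving actions of $\G$ and $\La$, which have fundamental domains $D_\G$ and $D_\La$ of finite measure. For $\om\in\Omega$ define $\Phi_\om:\G\to\La$ by
\[
\Phi_\om(\g)=\la\iff\la^{-1}\g^{-1}\om\in D_\La .
\]
The coupling is \emph{$L^r$ from $\G$ to $\La$} if $D_\La$ can be chosen so that $\int_{D_\La}|\Phi_\om(\g)|^r\,dm<\infty$ for every $\g\in\G$, where $|\cdot|$ is a word length. The groups are \emph{$L^r$-measure equivalent} if some coupling is $L^r$ in both directions.
\end{defn}

In the next two statements $X=\mathbf H^n_{\mathbb K}$ is the hyperbolic space over $\mathbb K=\mathbb R,\mathbb C,\mathbb H$ or $\mathbb O$, with $n\ge2$ and $X\neq\mathbf H^2_{\mathbb R}$. The number $Q$ is respectively $n-1$, $2n$, $4n+2$ or $22$.

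\begin{theoremintro}[Rigidity]\label{thm:A}
Let $\G$ be a lattice in $\Isom(X)$ and $\Delta$ a finitely generated group. Assume that they have a coupling which is $L^{r_1}$ in one direction and $L^{r_2}$ in the other, where $r_1,r_2\in(0,1]$ and $r_1r_2\ge1/Q$. Then there is a homomorphism $\Delta\to\Isom(X)$ with finite kernel whose image is a lattice. In particular this holds if $\G$ and $\Delta$ are $L^1$-measure equivalent.
\end{theoremintro}

Theorem~\ref{thm:A} is deduced from a description of couplings between lattices, in which only one direction is constrained.

\begin{theoremintro}[Tautness]\label{thm:B}
Let $\G,\La$ be uniform lattices in $\Isom(X)$, and let $\Omega$ be a coupling that is $L^{1/Q}$ from $\G$ to $\La$. Then there is an essentially unique measurable map $\varphi:\Omega\to\Isom(X)$ with $\varphi_{\g\la\om}=\la\varphi_\om\g^{-1}$.
\end{theoremintro}

In the language of \cite{BFS}, it follows that $\Isom(X)$ is $1$-taut. The plane must be excluded, as two different hyperbolic structures on a closed surface show.

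\subsubsection{Refinements}
The proof uses one analytic property of $\partial X$, so I work in a wider setting.

\begin{defn}
A \emph{model} is a triple $(\G,X,d)$ of the following kind. The space $X$ is proper, geodesic and Gromov hyperbolic. The group $\G$ is non-elementary and acts on $X$ isometrically, properly and cocompactly. Finally $d$ is a metric on $Z=\partial X$ comparable to $e^{-(\xi|\eta)}$, where $(\cdot|\cdot)$ is the Gromov product at a base point $o$.

Let $Q$ be the Hausdorff dimension of $(Z,d)$ and $\mu$ the normalized Hausdorff measure. The model satisfies $(P_p)$ if $1\le p<Q$ and there is $C$ such that every Lipschitz function $F:Z\to\mathbb R$ satisfies
\[
\int\Big|F-\int F\,d\mu\Big|\,d\mu\le C\Big(\int(\Lip F)^p\,d\mu\Big)^{1/p}.
\]
Here $\Lip F$ is the pointwise Lipschitz constant.
\end{defn}

Any visual metric gives a model after rescaling $X$. I write $Z',Q',\mu'$ for the objects attached to a second model.

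\begin{theoremintro}\label{thm:C}
Let $(\G,X,d)$ be a model satisfying $(P_p)$, let $(\La,X',d')$ be any model, and let $\Omega$ be a coupling that is $L^{p/Q}$ from $\G$ to $\La$. Then $Q'\ge Q$.

If $Q'=Q$, there is a measurable family of biLipschitz homeomorphisms $\varphi_\om:Z\to Z'$ with $\varphi_{\g\la\om}=\la\varphi_\om\g^{-1}$. They change metric cross-ratios by at most a fixed factor, so $\G$ and $\La$ are quasi-isometric. If $X,X'$ are $\mathrm{CAT}(-1)$ and $d,d'$ are exactly $e^{-(\cdot|\cdot)}$, then the $\varphi_\om$ preserve cross-ratios.
\end{theoremintro}

Let $I_{b,q}$, for $b\ge5$ and $q\ge3$, be Bourdon's building. Its chambers are regular right-angled hyperbolic $b$-gons, $q$ of them along each edge.

\begin{theoremintro}\label{thm:D}
Let $(\G,X,d)$ be a model satisfying $(P_p)$. There is a locally compact group $G$ of homeomorphisms of $Z$, into which $\G$ maps with finite kernel as a uniform lattice, with the following property. Suppose that a finitely generated group $\Delta$ has a coupling with $\G$ that is $L^{r_1}$ in one direction and $L^{r_2}$ in the other, where $r_1,r_2\in(0,1]$ and $r_1r_2\ge p/Q$. Then $\Delta$ maps with finite kernel onto a lattice in $G$.

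If $\G$ is a uniform lattice in $\Isom(I_{b,q})$, this holds with $G=\Isom(I_{b,q})$, $p=1$ and $Q=1+\log(q-1)/\operatorname{arccosh}\frac{b-2}{2}$.
\end{theoremintro}

Theorem~\ref{thm:C} also yields a measurable form of the entropy rigidity theorem of Hamenst\"adt and Bourdon (see \cite{Bo}).

\begin{corollaryintro}\label{cor:E}
Let $X$ and $Q$ be as in Theorem~\ref{thm:A}, with maximal curvature $-1$, and let $\G\le\Isom(X)$ be a uniform lattice. Let a non-elementary group $\La$ act properly and cocompactly on a proper $\mathrm{CAT}(-1)$ space $X'$. If some coupling is $L^{1/Q}$ from $\G$ to $\La$, then the critical exponent of $\La$ is at least $Q$. In case of equality there is an isometric embedding $X\to X'$ that is onto at infinity.
\end{corollaryintro}

\subsection{About the Proof}

\subsubsection{The principle}
One motivation is Grayevsky's work \cite{Gr} on sublinear distortions of lattices. It is organized around one idea. A constraint that deteriorates with the distance from the base point is a uniform bound near the base point, and a configuration described in terms of a group orbit can be moved there by the group. The weak constraint then turns out to hold uniformly. The argument below resembles this idea, though it uses none of the theorems of \cite{Gr}.

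The maps $\Phi_\om$ invite the comparison. For an integrable coupling their jumps along a typical path grow sublinearly, so they resemble sublinear biLipschitz equivalences; compare Austin \cite{Au}. Sublinear errors alone do not suffice in rank one. As is discussed in \cite{Gr}, Pallier's sublinearly quasiconformal maps \cite{Pa} lack the regularity that Mostow's argument needs.

A coupling, however, has two groups acting on it, and a configuration can be pulled back by either one. Pulling back by $\G$ bounds how often an edge has a long image. Pulling back by $\La$ bounds how many of these long images pass a given point. Neither bound deteriorates with the distance to the base point.

\subsubsection{The argument}
\begin{enumerate}
\item \emph{A boundary map.} The two bounds show that $\Phi_\om$ has a limit $\varphi_\om$ along almost every ray.
\item \emph{Length and area.} By $(P_p)$, a discrete derivative of $\varphi_\om$ cannot tend to zero in $L^p$. Interpolating between the two bounds makes its $p$-th power uniformly integrable, and this is where the exponent $p/Q$ appears. If $\varphi_\om$ were singular, the derivative would tend to zero in measure. So $\varphi_\om$ is not singular.
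\item \emph{Cross-ratios.} Ergodicity on pairs of boundary points now forces $\varphi_\om$ to preserve cross-ratios.
\end{enumerate}

Step (2) descends from the length--area arguments of Mostow \cite{Mo} and Pansu \cite{Pan}. Measuring Sobolev regularity by a weak-type bound on the edges of a hyperbolic graph is an idea of Connes, Sullivan and Teleman, developed by Bonk and Saksman \cite{BS}. Limits along rays as in step (1) are standard in $\ell^p$-cohomology \cite{BP3}. Step (3) adapts an argument of Sullivan \cite{Su}. The passage from self-couplings to arbitrary groups is Furman's \cite{Fu}, in the form given in \cite{BFS}.

\subsection{Possible Improvements and Related Work}
Couplings with exponents below $1$ were studied systematically by Delabie, Koivisto, Le Ma\^itre and Tessera \cite{DKLT}. L\'opez Neumann and Paucar have used $L^p$-cohomology to compare conformal dimensions under couplings of high integrability. I do not know whether the exponents above are optimal, and the argument says nothing about couplings with no moment condition.

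\begin{question}
Does Theorem~\ref{thm:B} hold for $\mathbf H^n_{\mathbb R}$ and $\mathbf H^n_{\mathbb C}$ with an exponent smaller than $1/Q$?
\end{question}

\subsection{Organization of Paper}
Section~\ref{sec:prelim} collects the background. Sections~\ref{sec:boundary}, \ref{sec:length} and~\ref{sec:cross} carry out the three steps and prove Theorem~\ref{thm:C}. The other results are deduced in Section~\ref{sec:lattices}.

\section{Preliminaries}\label{sec:prelim}

The notation $A\lesssim B$ means $A\le CB$ with $C$ independent of the variables in play, and $A\asymp B$ means $A\lesssim B\lesssim A$.

\subsection{Geometry of a Model}
In a model put $|\g|=d_X(o,\g o)$ and $(\g|\g')=(\g o|\g'o)$. Since the orbit map is a quasi-isometry, this length may replace the word length in Definition~\ref{def:coupling}.

Every point of $X$ is uniformly close to a ray from $o$. So there is a map $u:\G\to Z$ with $(\g o|u(\g))\ge|\g|-C$. A sequence $\g_no$ converges to $\xi\in Z$ exactly when $|\g_n|\to\infty$ and $u(\g_n)\to\xi$. The first item below is due to Coornaert \cite{Co}. The others are direct consequences of hyperbolicity and cocompactness.

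\begin{lem}\label{lem:geom}
In every model the following hold.
\begin{enumerate}
\item $\mu(B(\xi,t))\asymp t^Q$ for $t\le1$, and $\#\{\g:|\g|\le R\}\asymp e^{QR}$ for $R\geq 0$. The measure $\g_*\mu$ is equivalent to $\mu$, and $\g_*\mu\lesssim e^{Q|\g|}\mu$.
\item $d(u(\g),u(\g'))\lesssim e^{-(\g|\g')}$.
\item For every $T$ there is $C_T$ such that $|\g^{-1}\g'|\le C_T$ whenever $|\g|,|\g'|\in[k-T,k+T]$ and $d(u(\g),u(\g'))\le Te^{-k}$.
\item For every $T$ there is $C_T$ such that $\g^{-1}\big(Z\setminus B(u(\g),C_Te^{-|\g|})\big)$ has diameter at most $1/T$, for all $\g$.
\item There is $D$ such that, with $\G_k=\{\g:k\le|\g|\le k+D\}$, the balls $B(u(\g),De^{-k})$, $\g\in\G_k$, cover $Z$ for every $k\geq 1$.
\end{enumerate}
\end{lem}

Choose Borel maps $\g_k:Z\to\G_k$ with $\xi\in B(u(\g_k(\xi)),De^{-k})$. The points $\g_k(\xi)o$ follow a ray to $\xi$ at bounded distance, and
\begin{equation}\label{eq:fibre}
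\mu\{\xi:\g_k(\xi)=\g\}\lesssim e^{-Qk}.
\end{equation}
By item (3) there is a finite set $S\subset\G$, containing $1$, such that $\g^{-1}\g'\in S$ whenever $\g\in\G_k$, $\g'\in\G_k\cup\G_{k+1}$ and $d(u(\g),u(\g'))\le10De^{-k}$. Any larger finite set serves equally well.

\subsection{Ergodic Theory on the Boundary}

\begin{thm}\label{thm:erg}
In every model the following hold.
\begin{enumerate}
\item There is a $\G$-invariant measure $M\asymp d(\xi,\eta)^{-2Q}\,\mu\otimes\mu$ on the distinct pairs in $Z$. If $X$ is $\mathrm{CAT}(-1)$ and $d=e^{-(\cdot|\cdot)}$, one can take $M=d^{-2Q}\mu\otimes\mu$.
\item For every ergodic probability preserving action of $\G$ on a space $Y$, the diagonal action on $Y\times Z\times Z$ is ergodic.
\item The action of $\G$ on $(Z,\mu)$ is amenable in the sense of Zimmer.
\end{enumerate}
\end{thm}

The first two items are proved by Bader and Furman \cite{BF}; for symmetric spaces the second is Moore's ergodicity theorem \cite{Zi}. The third is due to Adams \cite{Ad}.

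\subsection{Examples}\label{sec:examples}
Let $X$ be a rank one symmetric space with maximal curvature $-1$. Then $e^{-(\cdot|\cdot)}$ is a metric on $Z$, biLipschitz to the round metric in the real case and to the Carnot--Carath\'eodory metric otherwise. Its dimension is the number $Q$ of Theorem~\ref{thm:A}, and the Poincar\'e inequality holds with exponent $1$ \cite{Je,HK}. So $(P_1)$ holds when $X\ne\mathbf H^2_{\mathbb R}$. By Bourdon \cite{Bo}, a cross-ratio preserving embedding of $Z$ in the boundary of a $\mathrm{CAT}(-1)$ space extends to an isometric embedding of $X$.

For $I_{b,q}$ let $X$ be the suitably rescaled graph of chambers. Bourdon and Pajot proved that it has a visual metric which satisfies $(P_1)$ and has the dimension stated in Theorem~\ref{thm:D} \cite{BP1}. They also proved that every quasi-M\"obius homeomorphism of the boundary is induced by an isometry of the building \cite{BP2}.

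More generally, a model satisfies $(P_p)$ for some $p$ whenever $Q>1$ and $d$ realizes the Ahlfors regular conformal dimension of $Z$. This follows by combining \cite{BK}, \cite{HK} and \cite{KZ}.

\subsection{Couplings}
The definition of $\Phi_\om$ gives
\begin{equation}\label{eq:equiv}
\Phi_{\g\la\om}(\g\g')=\la\,\Phi_\om(\g').
\end{equation}
The group $\G$ preserves a finite measure on $\Omega/\La\cong D_\La$, and $\La$ preserves one on $\Omega/\G\cong D_\G$. A coupling is \emph{ergodic} if $\G\times\La$ acts ergodically, and then both quotient actions are ergodic. Every coupling is an integral of ergodic ones with the same fundamental domains \cite{Fu}. The $L^r$ condition passes to almost every component.

\begin{lem}[cf.\ \cite{BFS,DKLT}]\label{lem:compose}
Let $r,r'\in(0,1]$. Let $\Omega$ be $L^r$ from $\G_1$ to $\G_2$, and let $\Omega'$ be $L^{r'}$ from $\G_2$ to $\G_3$. Then the coupling $(\Omega\times\Omega')/\G_2$ is $L^{rr'}$ from $\G_1$ to $\G_3$.
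\end{lem}

\begin{proof}
With the fundamental domain $D_{\G_2}\times D'_{\G_3}$, the associated maps are $\Phi'_{\om'}\circ\Phi_\om$. Subadditivity of $t^{r'}$ and invariance of the measure give $\int|\Phi'_{\om'}(\delta)|^{r'}d\om'\lesssim|\delta|$ for $\delta\in\G_2$. By H\"older's inequality $\int|\Phi'_{\om'}(\delta)|^{rr'}d\om'\lesssim|\delta|^r$. Take $\delta=\Phi_\om(\g)$ and integrate over $\om$.
\end{proof}

\section{The Boundary Map}\label{sec:boundary}

Until the end of Section~\ref{sec:cross} the hypotheses are those of Theorem~\ref{thm:C}, and $r=p/Q<1$. I assume in addition that $Q'\le Q$ and that the coupling is ergodic. The second assumption is removed at the end. The letter $u$ also denotes the map $\La\to Z'$, and $o'$ is the base point of $X'$.

\subsection{Pulling Back to the Base Point}
After translating $D_\G$, the set $E=D_\G\cap D_\La$ has positive measure. A translate of a fundamental domain is a fundamental domain. So for $F\ge0$,
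\begin{align}
\int_EF(\g^{-1}\om)\,dm&\le\int_{D_\La}F\,dm\quad\text{if $F$ is $\La$-invariant},\label{eq:pullG}\\
\int_EF(\la^{-1}\om)\,dm&\le\int_{D_\G}F\,dm\quad\text{if $F$ is $\G$-invariant}.\label{eq:pullL}
\end{align}
The right-hand sides do not depend on $\g$ or $\la$. This resembles the principle of \cite{Gr}.

I measure the images of the edges at $\g$ in two ways, inside $X'$ and as seen from $o'$:
\[
\ell_\om(\g)=1+\max_{s\in S}\big|\Phi_\om(\g)^{-1}\Phi_\om(\g s)\big|,\qquad
g_\om(\g)=\max_{s\in S}d'\big(u(\Phi_\om(\g)),u(\Phi_\om(\g s))\big).
\]
Say that $\g$ has \emph{type $j$} for $\om$ if $2^j\le\ell_\om(\g)<2^{j+1}$. Let $a_j$ be the measure of the set of $\om\in D_\La$ for which $1$ has type $j$. The $L^r$ hypothesis says that
\begin{equation}\label{eq:moment}
\sum_{j\ge0}2^{jr}a_j<\infty .
\end{equation}

\begin{lem}\label{lem:count}
For all $j\geq 0$, $\g\in\G$ and $R\in\mathbb R$:
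\begin{enumerate}
\item $m\{\om\in E:\g\text{ has type }j\}\le a_j$.
\item $\int_E\#\{\g'\text{ of type }j:g_\om(\g')\ge e^{-R}\}\,dm\lesssim2^ja_je^{Q'R}$.
\end{enumerate}
Moreover, $\Phi_\om$ is finite-to-one for almost every $\om$.
\end{lem}

\begin{proof}
By \eqref{eq:equiv}, $\ell_\om(\g)=\ell_{\g^{-1}\om}(1)$, and $\om\mapsto\ell_\om(1)$ is $\La$-invariant. So (1) follows from \eqref{eq:pullG}.

For (2), let $R_0$ be such that $\La o'$ is $R_0$-dense in $X'$. Let $I_\om(\g)$ be the set of $\la$ for which $\la o'$ lies within $R_0$ of a geodesic from $\Phi_\om(\g)o'$ to $\Phi_\om(\g s)o'$, for some $s\in S$. Then $\#I_\om(\g)\lesssim\ell_\om(\g)$. Put
\[
N_\om(\la)=\#\{\g\text{ of type }j:\la\in I_\om(\g)\}.
\]
This is a $\G$-invariant function of $\om$, and $N_\om(\la)=N_{\la^{-1}\om}(1)$. Unfolding along $\G$ and folding along $\La$ gives
\[
\int_{D_\G}N_\om(1)\,dm=m\{\om\in\Omega:1\text{ has type }j,\ 1\in I_\om(1)\}
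=\int_{D_\La}\mathbf 1_{\{1\text{ has type }j\}}\,\#I_\om(1)\,dm\lesssim2^ja_j .
\]
By \eqref{eq:pullL}, $\int_EN_\om(\la)\,dm\lesssim2^ja_j$ for every $\la$.

Suppose that $g_\om(\g')\ge e^{-R}$. By Lemma~\ref{lem:geom}(2), $(\Phi_\om(\g')|\Phi_\om(\g's))\le R+C$ for some $s\in S$. A geodesic between these two orbit points then passes within $R+C'$ of $o'$. Hence $I_\om(\g')$ contains some $\la$ with $|\la|\le R+C''$. There are $\lesssim e^{Q'R}$ such $\la$, and summing $N_\om(\la)$ over them proves (2).

The same unfolding gives $\int_{D_\G}\#\Phi_\om^{-1}(\la)\,dm=m(D_\La)<\infty$, which proves the last assertion.
\end{proof}

The function $g_\om$ is bounded and $Q'\le Q$. Summing Lemma~\ref{lem:count}(2) over the ranges $e^{-i}\le g_\om<e^{1-i}$ therefore gives, for $R\ge1$,
\begin{equation}\label{eq:sums}
\int_E\sum_{\text{type }j}g_\om(\g)^{2Q}\,dm\lesssim2^ja_j,\qquad
\int_E\sum_{\substack{\text{type }j\\ g_\om(\g)\ge e^{-R}}}g_\om(\g)^{Q}\,dm\lesssim
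\begin{cases}2^ja_jR&\text{if }Q'=Q,\\ 2^ja_j&\text{if }Q'<Q.\end{cases}
\end{equation}

\subsection{Conical Limits}
Write $\varphi_\om(\xi)=\zeta$ if $\Phi_\om(\g_n)o'\to\zeta\in Z'$ for every sequence $\g_no\to\xi$ that stays at bounded distance from a ray to $\xi$. This definition does not involve $m$. By \eqref{eq:equiv}, $\varphi_{\g\la\om}=\la\varphi_\om\g^{-1}$ wherever either side is defined.

\begin{prop}\label{prop:limit}
For almost every $\om$, the map $\varphi_\om$ is defined $\mu$-almost everywhere, and the measure $\nu_\om=(\varphi_\om)_*\mu$ has no atoms.
\end{prop}

\begin{proof}
Apply H\"older's inequality with exponent $2Q$, using \eqref{eq:sums} and Lemma~\ref{lem:count}(1):
\[
\int_Ee^{-Qk}\sum_{\g\in\G_k\text{ of type }j}g_\om(\g)\,dm
\lesssim\big(e^{-Qk}2^ja_j\big)^{\frac1{2Q}}a_j^{1-\frac1{2Q}}
=e^{-k/2}\,2^{\frac j{2Q}}a_j .
\]
Since $1/(2Q)\le r$, this is summable over $j$ and $k$. By \eqref{eq:fibre}, $\sum_kg_\om(\g_k(\xi))<\infty$ for almost every $(\om,\xi)\in E\times Z$.

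As $\g_{k+1}(\xi)\in\g_k(\xi)S$, the points $u(\Phi_\om(\g_k(\xi)))$ converge to some $\zeta$. So do the points $u(\Phi_\om(\g_k(\xi)s))$ for $s\in S$. The set $S$ can be taken arbitrarily large, and $\Phi_\om$ is finite-to-one. Hence $\varphi_\om(\xi)=\zeta$. The set of $\om$ for which $\varphi_\om$ is defined almost everywhere is invariant and has positive measure, so it is conull.

The set $\{(\om,\xi,\eta):\varphi_\om(\xi)=\varphi_\om(\eta)\}$ is invariant, hence null or conull by Theorem~\ref{thm:erg}(2). Suppose that it is conull. Then $\varphi_\om$ is essentially constant, and its value defines a $\La$-equivariant map $\Omega/\G\to Z'$. This produces a finite $\La$-invariant measure on $Z'$, which is impossible for a non-elementary group. So the set is null, and $\nu_\om$ has no atoms.
\end{proof}

\section{Length and Area}\label{sec:length}

The goal of this section is the following statement.

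\begin{prop}\label{prop:nonsing}
One has $Q'=Q$, and the set of $\om$ for which $\nu_\om$ is not singular to $\mu'$ has positive measure.
\end{prop}

\paragraph{\textbf{Argument and Use of the Moment Condition.}}
The quantity $x(\om,\g)=e^{|\g|}g_\om(\g)$ plays the role of the derivative of $\varphi_\om$ at the point $u(\g)$ and the scale $e^{-|\g|}$. I average it over the first $n$ scales, using the measure on $E\times\G$ given by
\[
\E_n(F)=\frac1n\sum_{k=1}^ne^{-Qk}\sum_{\g\in\G_k}\int_EF(\om,\g)\,dm .
\]
Its total mass is bounded independently of $n$. Proposition~\ref{prop:nonsing} follows at once from the three lemmas below. The first uses $(P_p)$, the second uses \eqref{eq:moment}, and the third describes the singular case.

\begin{lem}\label{lem:lower}
$\liminf_n\E_n(x^p)>0$.
\end{lem}

\begin{proof}
Fix a typical $\om\in E$. Since $\nu_\om$ has no atoms, there is a $1$-Lipschitz function $f:Z'\to\mathbb R$ for which $f\circ\varphi_\om$ is not essentially constant. Let $(\chi_\g)_{\g\in\G_k}$ be a partition of unity on $Z$ in which $\chi_\g$ is $Ce^k$-Lipschitz and supported in $B(u(\g),2De^{-k})$. Put
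\[
F_k=\sum_{\g\in\G_k}f\big(u(\Phi_\om(\g))\big)\chi_\g .
\]
Near a point $\xi$, only the elements $\g\in\g_k(\xi)S$ contribute to this sum. Therefore
\[
\big|F_k(\xi)-f\big(u(\Phi_\om(\g_k(\xi)))\big)\big|\le g_\om(\g_k(\xi)),\qquad
\Lip F_k(\xi)\lesssim e^kg_\om(\g_k(\xi)).
\]
By the first inequality and the proof of Proposition~\ref{prop:limit}, $F_k\to f\circ\varphi_\om$ almost everywhere and boundedly. So the left side of $(P_p)$ for $F_k$ has a positive limit. The second inequality and \eqref{eq:fibre} now give
\[
\liminf_k\ e^{-Qk}\sum_{\g\in\G_k}x(\om,\g)^p>0 .
\]
Average over $k\le n$ and apply Fatou's lemma on $E$.
\end{proof}

\begin{lem}\label{lem:upper}
Suppose that $Q'<Q$, or that $\E_n\{x\ge\varepsilon\}\to0$ for every $\varepsilon>0$. Then $\E_n(x^p)\to0$.
\end{lem}

\begin{proof}
Put $\tau_n=1$ if $Q'=Q$ and $\tau_n=1/n$ if $Q'<Q$. Fix $\varepsilon\in(0,1)$ and let $n\ge\log(1/\varepsilon)$. Let $B_j$ be the set of pairs $(\om,\g)$ of type $j$ with $x\ge\varepsilon$.

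If $(\om,\g)\in B_j$ and $\g\in\G_k$ with $k\le n$, then $g_\om(\g)\ge e^{-2n-D}$ and $e^{-Qk}x^Q\lesssim g_\om(\g)^Q$. Each $\g$ lies in boundedly many of the sets $\G_k$. So \eqref{eq:sums} and Lemma~\ref{lem:count}(1) give
\[
\E_n(x^Q\mathbf 1_{B_j})\lesssim\tau_n2^ja_j,\qquad
\E_n(B_j)\lesssim\min\big\{a_j,\ \E_n\{x\ge\varepsilon\}\big\}.
\]
Since $r=p/Q$, H\"older's inequality on each $B_j$ yields
\[
\E_n(x^p)\lesssim\varepsilon^p+\sum_{j\ge0}(\tau_n2^ja_j)^r\min\big\{a_j,\ \E_n\{x\ge\varepsilon\}\big\}^{1-r},
\]
with a constant independent of $\varepsilon$ and $n$. The $j$-th term is at most $2^{jr}a_j$, which is summable by \eqref{eq:moment}. Under either hypothesis each term tends to $0$ as $n\to\infty$. Hence $\limsup_n\E_n(x^p)\lesssim\varepsilon^p$ for every $\varepsilon$.
\end{proof}

\begin{lem}\label{lem:singular}
Suppose that $Q'=Q$ and that $\nu_\om$ is singular to $\mu'$ for almost every $\om\in E$. Then $\E_n\{x\ge\varepsilon\}\to0$ for every $\varepsilon>0$.
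\end{lem}

\begin{proof}
Let $T(\om)$ be the least positive integer $T$ such that:
\begin{enumerate}
\item $\ell_\om(1)\le T$;
\item $\#\Phi_\om^{-1}(\Phi_\om(1))\le T$;
\item the measure $(\Phi_\om(1)^{-1})_*\nu_\om$ gives mass at most $\frac12$ to every set of diameter at most $1/T$.
\end{enumerate}
This function is $\La$-invariant. It is finite almost everywhere by Lemma~\ref{lem:count} and Proposition~\ref{prop:limit}. Call $\g$ \emph{$T$-good} for $\om$ if $T(\g^{-1}\om)\le T$. By \eqref{eq:pullG}, the $\E_n$-mass of the pairs that are not $T$-good tends to $0$ as $T\to\infty$, uniformly in $n$.

By dominated convergence it therefore suffices to fix $T$, $\varepsilon$ and a typical $\om\in E$, and to show that
\begin{equation}\label{eq:goal}
\#\{\g\in\G_k:\g\text{ is $T$-good and }x(\om,\g)\ge\varepsilon\}=o(e^{Qk}).
\end{equation}
Let $\g$ be counted in \eqref{eq:goal}, and put $\la=\Phi_\om(\g)$. By (2), each $\la$ arises from at most $T$ elements $\g$. I claim that $\la$ has two properties.

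First, $|\la|\le k+C_1$, where $C_1$ depends on $T$ and $\varepsilon$. Indeed $g_\om(\g)\ge\varepsilon e^{-k-D}$. By Lemma~\ref{lem:geom}(2), the product $(\la|\Phi_\om(\g s))$ is at most $k$ plus a constant for some $s\in S$. By (1), this product is at least $|\la|-T$.

Second, let $B_\la=B(u(\la),C_Te^{-|\la|})$ be the ball from Lemma~\ref{lem:geom}(4). Condition (3) for $\g^{-1}\om$ concerns the measure $(\la^{-1}\varphi_\om\g)_*\mu$. It shows that $(\varphi_\om)_*\g_*\mu$ gives mass at least $\frac12$ to $B_\la$. Since $\g_*\mu\lesssim e^{Qk}\mu$, there is $c>0$ with
\[
\nu_\om(B_\la)\ge ce^{-Qk}.
\]

It remains to count the $\la$ with these two properties. Fix $L>0$. Those with $|\la|<k-L$ number $\lesssim e^{-QL}e^{Qk}$. For the others, the balls $B(u(\la),e^{-k})$ have measure $\asymp e^{-Qk}$. Their overlap is bounded independently of $k$, by Lemma~\ref{lem:geom}(3). They all lie in the set
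\[
W_k=\big\{z\in Z':\nu_\om\big(B(z,(1+C_Te^L)e^{-k})\big)\ge ce^{-Qk}\big\}.
\]
The measure $\mu'$ is doubling and $\nu_\om$ is singular to it. So Lebesgue's differentiation theorem gives $\nu_\om(B(z,t))/t^Q\to0$ for $\mu'$-almost every $z$. Thus $\mu'(W_k)\to0$, and the number of these $\la$ is $o(e^{Qk})$. As $L$ is arbitrary, \eqref{eq:goal} follows.
\end{proof}

\section{From Absolute Continuity to Cross-Ratios}\label{sec:cross}

From now on $Q'=Q$. The rest of the proof of Theorem~\ref{thm:C} uses only ergodic theory. In particular it needs no moment condition from $\La$ to $\G$.

\begin{lem}\label{lem:iso}
For almost every $\om$, the map $\varphi_\om:(Z,\mu)\to(Z',\mu')$ is an isomorphism of measure classes.
\end{lem}

\begin{proof}
Let $A_\om\subset Z$ be the largest set, modulo null sets, such that $(\varphi_\om)_*(\mu|_{A_\om})\ll\mu'$. It is the preimage of a carrier of the absolutely continuous part of $\nu_\om$. It depends only on measure classes, so $A_{\g\la\om}=\g A_\om$. By Proposition~\ref{prop:nonsing} and Theorem~\ref{thm:erg}(2), $A_\om$ is conull for almost every $\om$. Hence $\nu_\om\ll\mu'$.

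Amenability of the action of $\La$ on $Z'$ provides a measurable map
\[
\psi:\Omega\times Z'\to\operatorname{Prob}(Z),\qquad\psi(\g\la\om,\la z)=\g_*\psi(\om,z);
\]
see \cite[Section 4.3]{Zi}. As $\nu_\om\ll\mu'$, the measure $\theta(\om,\xi)=\psi(\om,\varphi_\om(\xi))$ is defined almost everywhere. The map $\theta$ is $\La$-invariant and $\G$-equivariant. I claim that $\theta(\om,\xi)=\delta_\xi$.

Suppose not. By ergodicity the equality then fails almost everywhere. So $\theta(\om,\xi)$ gives positive mass to $Z\setminus\{\xi,\eta\}$ for almost every $(\om,\xi,\eta)$. For distinct $\xi,\eta,\zeta$, let $c(\xi,\eta,\zeta)$ be the set of $\g$ for which $\g o$ lies within a fixed large distance of all three sides of an ideal triangle with these vertices. It is equivariant, nonempty and of bounded size. The function
\[
\g\longmapsto\theta(\om,\xi)\{\zeta\ne\xi,\eta:\ \g\in c(\xi,\eta,\zeta)\}
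\]
is summable and nonzero. The set where it is maximal defines an equivariant map from $(\Omega/\La)\times Z\times Z$ to the countable set of nonempty finite subsets of $\G$. Some fibre of this map has positive measure. Its stabilizer is finite, and acts ergodically on the fibre by Theorem~\ref{thm:erg}(2). This is impossible because $\mu$ has no atoms.

The claim shows that $\varphi_\om$ is essentially injective. Finally, the set $\{(\om,z):\frac{d\nu_\om}{d\mu'}(z)>0\}$ is invariant and has positive measure. It is conull by Theorem~\ref{thm:erg}(2) for $\La$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Assume first that the coupling is ergodic. Proposition~\ref{prop:nonsing} excludes $Q'<Q$, so let $Q'=Q$. By Lemma~\ref{lem:iso}, the pullback of $M'$ under $\varphi_\om\times\varphi_\om$ has a positive density with respect to $M$. This density is a $\G\times\La$-invariant function on $\Omega\times Z\times Z$, hence a constant $\kappa$.

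Let $J_\om$ be the density of the pullback of $\mu'$ with respect to $\mu$, and put $h_\om=(J_\om/\sqrt\kappa)^{1/(2Q)}$. Theorem~\ref{thm:erg}(1) gives
\begin{equation}\label{eq:mobius}
d'\big(\varphi_\om(\xi),\varphi_\om(\eta)\big)\asymp h_\om(\xi)\,h_\om(\eta)\,d(\xi,\eta)\quad\text{for almost all }\xi,\eta .
\end{equation}
The constants depend only on the two models. In the $\mathrm{CAT}(-1)$ case \eqref{eq:mobius} is an equality.

Apply \eqref{eq:mobius} with two distinct typical points $\eta$. Since $d'$ is bounded, this shows that $h_\om$ is essentially bounded. So $\varphi_\om$ satisfies a Lipschitz inequality on almost all pairs. As $\mu$ has full support, $\varphi_\om$ agrees almost everywhere with a Lipschitz map. The same reasoning applies to its inverse. Thus $\varphi_\om$ agrees almost everywhere with a biLipschitz homeomorphism, which I again call $\varphi_\om$.

The factors $h_\om$ cancel in the cross-ratio
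\[
\frac{d(\xi_1,\xi_3)\,d(\xi_2,\xi_4)}{d(\xi_1,\xi_4)\,d(\xi_2,\xi_3)} .
\]
So the statements about cross-ratios hold almost everywhere, and by continuity everywhere. A quasi-M\"obius homeomorphism between the boundaries of two hyperbolic groups is induced by a quasi-isometry \cite{Pau}.

For a general coupling, apply the above to almost every ergodic component. The maps $\varphi_\om$ were defined as limits, without reference to the measure, so they form a single measurable equivariant family.
\end{proof}

\section{From Couplings to Lattices}\label{sec:lattices}

Fix a model $(\G,X,d)$. Let $G$ be a closed subgroup of $\operatorname{Homeo}(Z)$ that contains the image of $\G$ and acts properly on the space of distinct triples. The group $\G$ acts properly and cocompactly on that space. Hence $G$ is locally compact, and $\G$ maps to it with finite kernel as a uniform lattice. The next two statements follow \cite{Fu,BFS}; I include their short proofs.

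\begin{lem}\label{lem:icc}
Let $\G$ preserve a finite measure on a space $Y$, and let $F:Y\to G$ be measurable with $F(\g y)=\g F(y)\g^{-1}$. Then $F=1$ almost everywhere.
\end{lem}

\begin{proof}
Let $\g$ be loxodromic, with attracting and repelling points $\g^+$ and $\g^-$. By Poincar\'e recurrence, for almost every $y$ the sequence $\g^{-n}F(y)\g^n$ has a subsequence converging in $G$. If $F(y)\g^+\ne\g^+$, then $\g^{-n}F(y)\g^n\xi\to\g^-$ for every $\xi\ne\g^-$, and no subsequence converges to a homeomorphism. So $F(y)$ fixes all the points $\g^+$, which are dense in $Z$.
\end{proof}

\begin{prop}\label{prop:furman}
Let $\Omega$ be a coupling of $\G$ and $\Delta$. Suppose that there is a measurable map $\Theta:(\Omega\times\Omega)/\Delta\to G$ with $\Theta(\g\om,\g'\om')=\g\,\Theta(\om,\om')\,\g'^{-1}$. Then $\Delta$ maps with finite kernel onto a lattice in $G$.
\end{prop}

\begin{proof}
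The map $\Theta(\om,\om')\Theta(\om',\om'')\Theta(\om,\om'')^{-1}$ is invariant under the diagonal action of $\Delta$, and under $\G$ acting on $\om'$ or on $\om''$. It descends to a space of finite measure, on which the action of $\G$ on $\om$ conjugates it. By Lemma~\ref{lem:icc} it is trivial. That is,
\[
\Theta(\om,\om')\,\Theta(\om',\om'')=\Theta(\om,\om'')\quad\text{almost everywhere}.
\]
Fix a typical $\om_0$ and put $\Psi(\om)=\Theta(\om,\om_0)$. For $\delta\in\Delta$, this identity shows that
\[
\Psi(\om)^{-1}\Psi(\delta\om)=\Theta(\om,\om_0)^{-1}\Theta(\om,\delta^{-1}\om_0)
\]
is essentially independent of $\om$. Call it $\rho(\delta)^{-1}$. Then $\rho:\Delta\to G$ is a homomorphism, and $\Psi(\g\delta\om)=\g\Psi(\om)\rho(\delta)^{-1}$.

If $K\subset G$ is compact, then $m(\Psi^{-1}K)\le\#\{\g:\g\in KK^{-1}\}\cdot m(D_\G)<\infty$. Choose a set $A\subset D_\Delta$ of positive measure with $\Psi(A)$ relatively compact. The sets $\delta A$ are disjoint and have equal measure. So only finitely many $\rho(\delta)$ lie in any compact set, which means that $\rho$ has finite kernel and discrete image.

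The map $\Psi$ pushes the measure on $\Omega/\Delta$ to a finite $\G$-invariant measure on $G/\rho(\Delta)$. Averaging its translates over $G/\G$ gives a finite $G$-invariant measure. Hence $\rho(\Delta)$ is a lattice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B} and Corollary~\ref{cor:E}]
By Section~\ref{sec:examples}, Theorem~\ref{thm:C} applies with $p=1$. In the corollary, $Q'$ is the critical exponent of $\La$, so it is at least $Q$. When $Q'=Q$ the maps $\varphi_\om$ preserve cross-ratios, and Bourdon's theorem extends them to isometric embeddings. This proves the corollary. When $X'=X$ the extensions are isometries, which proves existence in Theorem~\ref{thm:B}. If $\tilde\varphi$ is a second equivariant map, apply Lemma~\ref{lem:icc} to $\tilde\varphi_\om\varphi_\om^{-1}$ and the action of $\La$ on $\Omega/\G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Consider the group of homeomorphisms of $Z$ that preserve the class of $\mu$ and multiply $M$ by a constant. Each of them satisfies \eqref{eq:mobius}, so they change cross-ratios by at most a fixed factor. By the Arzel\`a--Ascoli theorem, the closure $G$ of this group in $\operatorname{Homeo}(Z)$ acts properly on distinct triples. It contains the image of $\G$.

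Let $\Omega$ be the given coupling of $\G$ and $\Delta$. By Lemma~\ref{lem:compose}, the coupling $(\Omega\times\Omega)/\Delta$ of $\G$ with itself is $L^{r_1r_2}$, hence $L^{p/Q}$. Apply Theorem~\ref{thm:C} with the same model on both sides. Its proof shows that the resulting homeomorphisms lie in $G$. Their inverses form a map $\Theta$ as in Proposition~\ref{prop:furman}, which gives the conclusion.

For $I_{b,q}$ these homeomorphisms are quasi-M\"obius, so they are induced by isometries (Section~\ref{sec:examples}). Proposition~\ref{prop:furman} then applies with $G=\Isom(I_{b,q})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\G_0\le\Isom(X)$ be a uniform lattice. Because $X\ne\mathbf H^2_{\mathbb R}$, every lattice in $\Isom(X)$ is $L^1$-integrable (\cite[Section 3]{Sh}; see also \cite{BFS} for $\mathbf H^3_{\mathbb R}$). So the coupling $\Isom(X)$ of $\G_0$ and $\G$ is $L^1$ in both directions. By Lemma~\ref{lem:compose}, $\G_0$ and $\Delta$ have a coupling $\Omega$ with the same exponents $r_1$ and $r_2$.

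By the same lemma, the coupling $(\Omega\times\Omega)/\Delta$ of $\G_0$ with itself is $L^{1/Q}$. Theorem~\ref{thm:B} provides the map $\Theta$, and Proposition~\ref{prop:furman} with $G=\Isom(X)$ completes the proof.
\end{proof}

\begin{thebibliography}{DKLT}
\bibitem[Ad]{Ad} S. Adams, \emph{Boundary amenability for word hyperbolic groups and an application to smooth dynamics of simple groups}, Topology 33 (1994).
\bibitem[Au]{Au} T. Austin, \emph{Integrable measure equivalence for groups of polynomial growth}, Groups Geom. Dyn. 10 (2016).
\bibitem[BF]{BF} U. Bader and A. Furman, \emph{Some ergodic properties of metrics on hyperbolic groups}, arXiv:1707.02020.
\bibitem[BFS]{BFS} U. Bader, A. Furman and R. Sauer, \emph{Integrable measure equivalence and rigidity of hyperbolic lattices}, Invent. Math. 194 (2013).
\bibitem[BK]{BK} M. Bonk and B. Kleiner, \emph{Conformal dimension and Gromov hyperbolic groups with 2-sphere boundary}, Geom. Topol. 9 (2005).
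\bibitem[BS]{BS} M. Bonk and E. Saksman, \emph{Sobolev spaces and hyperbolic fillings}, J. Reine Angew. Math. 737 (2018).
\bibitem[Bo]{Bo} M. Bourdon, \emph{Sur le birapport au bord des $\mathrm{CAT}(-1)$-espaces}, Publ. Math. IH\'ES 83 (1996).
\bibitem[BP1]{BP1} M. Bourdon and H. Pajot, \emph{Poincar\'e inequalities and quasiconformal structure on the boundary of some hyperbolic buildings}, Proc. Amer. Math. Soc. 127 (1999).
\bibitem[BP2]{BP2} M. Bourdon and H. Pajot, \emph{Rigidity of quasi-isometries for some hyperbolic buildings}, Comment. Math. Helv. 75 (2000).
\bibitem[BP3]{BP3} M. Bourdon and H. Pajot, \emph{Cohomologie $\ell_p$ et espaces de Besov}, J. Reine Angew. Math. 558 (2003).
\bibitem[Co]{Co} M. Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993).
\bibitem[CZ]{CZ} K. Corlette and R. Zimmer, \emph{Superrigidity for cocycles and hyperbolic geometry}, Internat. J. Math. 5 (1994).
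\bibitem[DKLT]{DKLT} T. Delabie, J. Koivisto, F. Le Ma\^itre and R. Tessera, \emph{Quantitative measure equivalence between amenable groups}, Ann. H. Lebesgue 5 (2022).
\bibitem[FH]{FH} D. Fisher and T. Hitchman, \emph{Cocycle superrigidity and harmonic maps with infinite dimensional targets}, arXiv:math/0511666.
\bibitem[Fu]{Fu} A. Furman, \emph{Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. 150 (1999).
\bibitem[Gr]{Gr} I. Grayevsky, \emph{Sublinear rigidity of lattices in semisimple Lie groups}, arXiv preprint (2023).
\bibitem[HK]{HK} J. Heinonen and P. Koskela, \emph{Quasiconformal maps in metric spaces with controlled geometry}, Acta Math. 181 (1998).
\bibitem[Je]{Je} D. Jerison, \emph{The Poincar\'e inequality for vector fields satisfying H\"ormander's condition}, Duke Math. J. 53 (1986).
\bibitem[KZ]{KZ} S. Keith and X. Zhong, \emph{The Poincar\'e inequality is an open ended condition}, Ann. of Math. 167 (2008).
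\bibitem[MS]{MS} M. Moraschini and A. Savini, \emph{Multiplicative constants and maximal measurable cocycles in bounded cohomology}, Ergodic Theory Dynam. Systems 42 (2022).
\bibitem[Mo]{Mo} G. D. Mostow, \emph{Strong rigidity of locally symmetric spaces}, Ann. of Math. Studies 78, 1973.
\bibitem[Pa]{Pa} G. Pallier, \emph{Sublinear quasiconformality and the large-scale geometry of Heintze groups}, Conform. Geom. Dyn. 24 (2020).
\bibitem[Pan]{Pan} P. Pansu, \emph{Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative}, Ann. Acad. Sci. Fenn. 14 (1989).
\bibitem[Pau]{Pau} F. Paulin, \emph{Un groupe hyperbolique est d\'etermin\'e par son bord}, J. London Math. Soc. 54 (1996).
\bibitem[Sh]{Sh} Y. Shalom, \emph{Rigidity, unitary representations of semisimple groups, and fundamental groups of manifolds with rank one transformation group}, Ann. of Math. 152 (2000).
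\bibitem[Su]{Su} D. Sullivan, \emph{Discrete conformal groups and measurable dynamics}, Bull. Amer. Math. Soc. 6 (1982).
\bibitem[Zi]{Zi} R. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.
\end{thebibliography}

\end{document}
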